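\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\Part}[2]{\par\medskip\noindent{\bfseries Part #1:} #2.\par}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\ep}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\sN}{\mathsf N}
\newcommand{\sI}{\mathsf I}
\newcommand{\sC}{\mathsf C}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bs}{\mathbf s}
\newcommand{\bc}{\mathbf c}

\title[Weakly coupled wave systems]{Global existence, blow up and sharp lifespan for all weakly coupled wave systems with power nonlinearities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
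We consider any finite system of wave equations whose right sides are positive combinations of terms $|u_j|^p$, $|\pa_tu_j|^p$ and $|\nabla u_j|^p$, with arbitrary powers $p>1$. From the powers we compute two numbers $\alpha$ and $\lambda$. In dimensions $n=2,3$, with no symmetry assumption, we prove that small data global existence holds if and only if $\alpha<(n-1)/2$, or $\alpha=(n-1)/2$ and $\lambda=0$. In the remaining critical cases $\ln T_\ep\approx\ep^{-1/\lambda}$, and for $\alpha>(n-1)/2$ we find the sharp power of $\ep$ in the lifespan $T_\ep$. The blow up half holds for every $n\ge2$. The existence half also holds for $n=4$ when all powers exceed $3/2$.
\end{abstract}

\keywords{Strauss conjecture; Glassey conjecture; weakly coupled system; critical curve; lifespan}
\subjclass[2020]{35L71, 35L52, 35B33, 35B44}
\maketitle

\section{Introduction}

This paper is concerned with the small data problem for the weakly coupled system
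\begin{equation}\label{sys}
\begin{cases}
\square u_i=F_i(u):=\displaystyle\sum_{\tau:j\to i}a_\tau|D_\tau u_j|^{p_\tau},\qquad 1\le i\le m,\\
(u,\pa_tu)|_{t=0}=\ep(f,g).
\end{cases}
\end{equation}
Here $\square=\pa_t^2-\Delta$, $x\in\R^n$, $n\ge2$, and $f,g$ are smooth and supported in the unit ball. Each of the finitely many nonlinear terms is viewed as an arrow $\tau:j\to i$, from the unknown it contains to the equation in which it stands. Loops and multiple arrows are allowed. An arrow carries a power $p_\tau>1$, a real coefficient $a_\tau$, and an operator $D_\tau\in\{1,\pa_t,\nabla_x\}$ of order $k_\tau\in\{0,1\}$. We ask when the lifespan $T_\ep$ is infinite for small $\ep$, and how large it is otherwise.

So far this question has been answered one system at a time. The equations $\square u=|u|^q$ and $\square u=|\pa_tu|^p$ are the subjects of the \emph{Strauss} conjecture \cite{John,Sid,GLS,YZ}, with critical power $q_c(n)$, and of the \emph{Glassey} conjecture (see \cite{HWY12}). For the mixed equation
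\begin{equation}\label{mixed}
\square u=|\pa_tu|^p+|u|^q,
\end{equation}
Han and Zhou \cite{HZ} found an additional blow up region. Hidano, Wang and Yokoyama \cite{HWY16} showed for $n=2,3$ that solutions are global on the new part of its boundary. Thus a critical case can go either way.

For two equations, the critical curve of $\square u=|v|^q$, $\square v=|u|^p$ is due to \cite{DGM,AKT}. For $\square u=|\pa_tv|^q$, $\square v=|\pa_tu|^p$, blow up was proved in \cite{Deng,ISW}, and matching existence results for radial data in \cite{KKS} and recently in \cite{DLW}. The system
\begin{equation}\label{HY}
\square u=|v|^q,\qquad\square v=|\pa_tu|^p
\end{equation}
was treated in \cite{HY,ISW} and by Dai, Fang and Wang \cite{DFW}. For $n=3$ and $q<2<p<3$, they obtained radial global solutions when $p(q-1)>2+1/(pq)$, and conjectured that this curve is critical. They also left open the sharp lifespan of \eqref{mixed} for $n=2$, $p\ge q=q_c$.

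The work closest to ours is that of Kadar \cite{Kadar}. He proposed to classify semilinear systems by balancing decay rates at null and timelike infinity, and confirmed the prediction for several non-critical systems. We prove such a classification for the whole class \eqref{sys}, including the critical cases and the lifespan.

We assume that an arrow leaves every $j$. This is no restriction, since otherwise $u_j$ is found from the other unknowns by solving a linear equation and can be deleted. Define $\beta_j$ and $\alpha_j$ by
\begin{equation}\label{bell}
\beta_j=\max_{\tau:j\to i}\Big(\frac{\beta_i+2}{p_\tau}-k_\tau\Big),\qquad
\alpha_j=\max_{\tau:j\to i}\frac{\max(\alpha_i,\beta_i)+1}{p_\tau},
\end{equation}
where the maxima run over all arrows leaving $j$. The right sides are contractions in the maximum norm, so the solution is unique. Put
\[
\alpha=\max_j\alpha_j,\qquad\beta=\max_j\beta_j,\qquad h=\frac{n-1}2,\qquad\Gamma=\max(\alpha-h,\beta-2h).
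\]
By \eqref{ab} below, $\Gamma$ has the sign of $\alpha-h$, and $\Gamma=\alpha-h$ for $n\ge3$.

The equations \eqref{bell} are a form of the balance proposed in \cite{Kadar}. Heuristically, $t^{-\alpha_j}$ and $t^{-\beta_j}$ are the sizes of $u_j$, on the light cone and inside it, which trigger blow up. A source $t^{-a}$ along the cone produces a wave $t^{1-a}$ in both regions, while a source $t^{-b}$ filling the interior produces $t^{2-b}$. Free waves have size $t^{-h}$ on the cone.

The critical case $\alpha=h$ needs a second number, which counts logarithmic losses. For $\tau:j\to i$, consider the nonnegative quantities
\begin{equation}\label{ABS}
A_\tau=p_\tau\alpha_j-1-\alpha_i,\qquad S_\tau=p_\tau\alpha_j-1-\beta_i,\qquad
B_\tau=p_\tau(\beta_j+k_\tau)-2-\beta_i.
\end{equation}
Let $\bc_i=1$ if $\alpha_i=\alpha=h$, and $\bc_i=0$ otherwise. We use three states: $\sN$ (near the cone), $\sI$ (interior) and $\sC$ (the corner region between them). A \emph{move} along $\tau$ leads from a state at $j$ to a state at $i$, according to the table
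\begin{equation}\label{moves}
\begin{array}{c|c|c}
\text{move}&\text{allowed if}&\text{gain}\\ \hline
\sN\to\sN&A_\tau=0&\bc_i\\
\sN\to\sC&A_\tau=S_\tau=0&\bc_i\\
\sC\to\sC&A_\tau=B_\tau=0&\bc_i+\mathbf 1_{S_\tau=0}\\ \hline
\sN\to\sI&S_\tau=0&0\\
\sI\to\sI&B_\tau=0&0\\
\sC\to\sI&B_\tau=S_\tau=0&1
\end{array}
\end{equation}
If $\bc_i=1$, each of the last three moves may end in $\sC$ instead of $\sI$. A \emph{chain} is a sequence of consecutive moves which starts in state $\sN$ at some $j$ with $\bc_j=1$. Writing $p_l$ and $r_l$ for the power and the gain of its $l$-th move, we set
\begin{equation}\label{lambda}
\lambda=\sup_{\text{infinite chains}}\ \sum_{l\ge1}\frac{r_l}{p_1p_2\cdots p_l}.
\end{equation}
This is a discounted optimization problem on a graph with $3m$ nodes, so finding $\lambda$ is a finite computation.

\begin{thm}\label{t1}
Let $n=2,3$, or let $n=4$ and all $p_\tau>3/2$. There are $\ep_0,c>0$, depending on the system and on $(f,g)$, such that for $0<\ep<\ep_0$ the problem \eqref{sys} has a unique $C^1$ solution supported in $|x|\le t+1$, whose lifespan satisfies
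\[
T_\ep\ge\begin{cases}
\infty&\text{if }\alpha<h,\text{ or if }\alpha=h,\ \lambda=0,\\
\exp(c\ep^{-1/\lambda})&\text{if }\alpha=h,\ \lambda>0,\\
c\ep^{-1/\Gamma}&\text{if }\alpha>h.
\end{cases}
\]
In the last case we assume $\beta\ne\alpha+1/2$ when $n=2$.
\end{thm}

Each of these bounds is sharp for every system with positive coefficients. The upper bounds hold in all dimensions.

\begin{thm}\label{t2}
Let $n\ge2$, all $a_\tau>0$, and $\int g_i\,dx>0$ for all $i$. Let $0<\ep\le1$, and let $u$ be a weak solution of \eqref{sys} on $[0,T)$, supported in $|x|\le t+1$, with
\[
u,\pa_tu\in C([0,T);L^1),\qquad D_\tau u_j\in C([0,T);L^{p_\tau})\quad\text{for all }\tau:j\to i.
\]
Then, with $C$ independent of $\ep$,
\[
T\le\begin{cases}
\exp(C\ep^{-1/\lambda})&\text{if }\alpha=h,\ \lambda>0,\\
C\ep^{-1/\Gamma}&\text{if }\alpha>h.
\end{cases}
\]
\end{thm}

For example, for \eqref{mixed} one finds
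\[
\alpha=\max\Big\{\frac{q+1}{q(q-1)},\ \frac1{p-1},\ \frac{q+1}{p(q-1)}\Big\}.
\]
The three entries give the Strauss power, the Glassey power and the curve of \cite{HZ}. If $\alpha=h$ and only one entry equals $h$, then $\lambda$ is $\frac1{q(q-1)}$, $\frac1{p-1}$ and $0$ respectively. The last value accounts for the result of \cite{HWY16}. The two questions of \cite{DFW} reduce to similar computations.

\begin{cor}\label{cor}
Let $n=2,3$. The lifespans below refer to small $\ep$ and data as in Theorem \ref{t2}.

\textup{(i)} For \eqref{mixed} with $p\ge q=q_c(n)$, we have $\ln T_\ep\approx\ep^{-q(q-1)}$.

\textup{(ii)} The system \eqref{HY} has small data global existence if and only if both of
\[
\alpha_u=\frac{q+1+1/p}{pq-1},\qquad\alpha_v=\frac{p+1+1/(pq)}{pq-1}
\]
are less than $h$. On the critical curve,
\[
\ln T_\ep\approx\begin{cases}
\ep^{-p(pq-1)}&\text{if }\alpha_u=h>\alpha_v,\\
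\ep^{-pq(pq-1)}&\text{if }\alpha_v=h>\alpha_u,\\
\ep^{-p(pq-1)/(pq+1)}&\text{if }\alpha_u=\alpha_v=h.
\end{cases}
\]
\end{cor}

For $n=3$, the equation $\alpha_v=1$ is the curve conjectured in \cite{DFW}. The non-critical three dimensional part of (ii) may overlap with the examples in \cite{Kadar}.

\begin{remark}
If $n=2$ and $\beta=\alpha+1/2$, the proof of Theorem \ref{t1} gives $T_\ep\gtrsim\ep^{-1/\gamma}$ for every $\gamma>\Gamma$. A logarithmic correction can really occur there, as it does for $\square u=u^2$ \cite{Lin}. We prove no existence result for $n\ge5$, and we do not treat distinct speeds (see \cite{DLW2}) or products of unknowns.
\end{remark}

The idea is to bound \eqref{sys} from above and from below by the same positive system in the two variables $\ln(t-|x|)$ and $\ln\frac t{t-|x|}$. For the upper bound we use hyperbolic coordinates, as in \cite{Tat}. The energy there is that of the scaling multiplier, which also appears in \cite{DLW}. The equation commutes with an elliptic operator on a manifold with a cylindrical end. This gives sharp decay from just over $n/2$ derivatives, which the nonlinearity can afford. For the lower bound we combine an integrated form of the Radon transform used in \cite{YZ} with Hardy's inequality, and then iterate in the manner of \cite{John,AKT}.

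Section \ref{s2} fixes notation. Theorem \ref{t1}, Theorem \ref{t2} and Corollary \ref{cor} are proved in Sections \ref{s3}, \ref{s4} and \ref{s5}.

\section{Notations}\label{s2}

We write $r=|x|$, $x=r\omega$ and $\pa=(\pa_t,\nabla_x)$. Constants, including those in $\lesssim$ and $\approx$, may depend on the system and on $(f,g)$, but not on $\ep$ or on the length of the time interval. From now on the data are placed at $t=2$, so that solutions are supported in $t-r\ge1$. When an arrow $\tau:j\to i$ is fixed, we drop the subscript $\tau$. We set
\[
H_i=h-\alpha_i,\qquad E_i=2h-\beta_i.
\]

By \eqref{bell},
\begin{equation}\label{tight}
\text{from every $j$ leave an arrow with $B=0$ and an arrow with $\min(A,S)=0$.}
\end{equation}
In particular, infinite chains exist when $\alpha=h$. The smallest $\alpha_j$ satisfies $p\alpha_j\ge\alpha_j+1$, so all $\alpha_j$ are positive, and then $\alpha_j>1/p$ for every arrow leaving $j$. An arrow with $B=0$ gives $\beta_j\le(\beta_i+2)/p\le\alpha_j+1/p$. Hence
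\begin{equation}\label{ab}
\beta<\alpha+\min(1,\alpha).
\end{equation}

For $\rho\in\R$, let $\phi_\rho(x)$ be the normalized measure of $\{\theta\in S^{n-1}:x\cdot\theta>\rho\}$. A spherical cap of height $y\le1$ has measure $\approx y^h$. Therefore, for $0<r\le t$ and $\xi>0$,
\begin{equation}\label{cap}
\phi_{t-\xi}(x)\lesssim(\xi/t)^h\,\mathbf 1_{t-r\le\xi},\qquad
\phi_{t-\xi}(x)\gtrsim(\xi/t)^h\quad\text{if }2(t-r)\le\xi\le2t.
\end{equation}
Since $\phi_\rho$ is an average of functions of $x\cdot\theta-\rho$, the equation $\square u=F$ implies
\begin{equation}\label{1d}
J_{tt}-J_{\rho\rho}=K,\qquad J(t,\rho)=\int u\,\phi_\rho\,dx,\quad K(t,\rho)=\int F\phi_\rho\,dx.
\end{equation}

\section{Proof of Theorem \ref{t1}}\label{s3}

\subsection{Preliminaries}
Let $p_*=\min p_\tau$. Fix $\kappa<p_*+1/2$, with $\kappa\in(3/2,2)$ if $n\le3$ and $\kappa\in(2,5/2)$ if $n=4$. Then $\kappa>n/2$. We need four lemmas, three of which are proved at the end of the section. The first is of a known type, see \cite{BS}.

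\begin{lmm}[Composition]\label{comp}
Let $\kappa\in(3/2,5/2)\setminus\{2\}$ and $p>\kappa-1/2$. For vector valued $w$ on $\R^d$, $d\ge1$,
\[
\big\||w|^p\big\|_{H^\kappa}\lesssim\|w\|_{L^\infty}^{p-1}\|w\|_{H^\kappa}.
\]
\end{lmm}

\begin{lmm}[Local existence]\label{loc}
There is a maximal solution with $(u,\pa u)\in C([2,T_\ep);H^\kappa)$. If $T_\ep<\infty$, then $|u|+|\pa u|$ is unbounded. For small $\ep$ we have $T_\ep>4$, and $(u,\pa u)$ is $O(\ep)$ in $H^\kappa((\frac52,\frac72)\times\R^n)$.
\end{lmm}

\begin{proof}
By Lemma \ref{comp} and the energy inequality, the Picard iterates are bounded in this class for a short time, and up to $t=4$ with norm $O(\ep)$ if $\ep$ is small. As $F$ is locally Lipschitz in $(u,\pa u)$, they converge in the energy norm. The same difference estimate gives uniqueness among solutions with bounded $(u,\pa u)$ and bounded support, also if a given forcing term is added. Lemma \ref{comp} and Gronwall's inequality give the continuation criterion.

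Since $\square$ is elliptic where the time frequency dominates, $u\in L^2_tH_x^{\kappa+1}$ and $\square u\in H^b_{loc}$ imply $u\in H_{loc}^{\min(\kappa+1,b+2)}$ in space-time. The chain rule allows $b=1$, which suffices if $\kappa<2$. If $\kappa>2$, we first get $u\in H^3_{loc}$, and then Lemma \ref{comp} allows $b=7/4$.
\end{proof}

Inside the cone $t>r$ we use the coordinates
\[
t=e^s\cosh\varrho,\qquad x=e^s\sinh\varrho\;\omega,\qquad\text{and put}\quad
\sigma=\frac{t^2-r^2}t=\frac{e^s}{\cosh\varrho}\approx t-r.
\]
We regard $\varrho\omega$ as a point of the manifold
\[
\M=(\R^n,\ d\varrho^2+\tanh^2\varrho\,d\omega^2),
\]
which has bounded geometry and a cylindrical end. Take $0\le\chi\in C_0^\infty(-1,1)$ whose integer translates sum to one. The functions
\[
\chi_{\mu\nu}=\chi(\ln\sigma-\mu)\,\chi(\ln(t/\sigma)-\nu),\qquad\mu,\nu=0,1,2,\dots,
\]
sum to one on $t-r\ge1$. On the support of $\chi_{\mu\nu}$, which we call a cell,
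\[
\sigma\approx e^\mu,\qquad t\approx e^{\mu+\nu},\qquad s=\mu+\nu/2+O(1),\qquad\varrho=\nu/2+O(1).
\]
All derivatives of $\chi_{\mu\nu}$, $\ln t$ and $\ln\sigma$ on $\R\times\M$ are uniformly bounded. We set
\[
[u]_{\mu\nu}=\|\chi_{\mu\nu}(u,\sigma\pa u)\|_{L^\infty_sH^\kappa(\M)},\qquad
\|F\|_{\mu\nu}=\|\chi_{\mu\nu}F\|_{L^2_sH^\kappa(\M)}.
\]
For $u$ supported in $t-r\ge1$, Lemma \ref{comp} in local charts and the Sobolev embedding give
\begin{equation}\label{nl}
\big\||Du|^p\big\|_{\mu\nu}\lesssim e^{-kp\mu}\max_{|\mu'-\mu|,|\nu'-\nu|\le1}[u]_{\mu'\nu'}^p.
\end{equation}

\begin{lmm}[Linear estimate]\label{lin}
There is an integer $C_0\ge0$ such that, if $F$ is supported in $t-r\ge1$ and $u$ is the forward solution of $\square u=F$, then
\[
[u]_{\mu\nu}\lesssim e^{-h(\mu+\nu)}\sum_{\substack{\mu'\le\mu+C_0\\ \mu'+\nu'\le\mu+\nu+C_0}}
e^{\mu'+n(\mu'+\nu')-h\max(\mu,\,\mu'+\nu')}\|F\|_{\mu'\nu'}.
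\]
\end{lmm}

Let $\gamma=\max(\Gamma,0)$. For $\tau:j\to i$ define, summing over nonnegative integers,
\[
\mathcal K_\tau\Phi(\mu,\nu)=\sum_{\substack{\mu_1+\mu_2+\mu_3=\mu\\ \nu_1+\nu_2=\nu}}
e^{-B\mu_1-S\mu_2-(E_i+p\gamma)\mu_3-A\nu_1-(H_i+p\gamma)\nu_2}\,\Phi(\mu_1,\mu_2+\nu_1).
\]

\begin{lmm}[Weights]\label{wt}
Let $L\ge2$ be an integer. Put $\vartheta=L^{-\lambda}$ if $\alpha=h$, and $\vartheta=1$ otherwise. There are positive functions $W_j(\mu,\nu)$ on $\mu+\nu<L$, with comparable values at neighboring points, such that
\begin{equation}\label{W}
\vartheta e^{-(E_i+\gamma)\mu-(H_i+\gamma)\nu}\le W_i,\qquad
\mathcal K_\tau(W_j^p)\lesssim W_i
\end{equation}
for all $i$ and all $\tau:j\to i$. The constants are independent of $L$.
\end{lmm}

\subsection{Proof of Theorem \ref{t1}}\

\Part1{Removing the data}
Let $\zeta(t)$ be smooth, zero for $t\le11/4$ and one for $t\ge3$. Then $\Theta=\square(\zeta u)-F(\zeta u)$ is supported in $11/4\le t\le3$, $t-r\ge1$. By Lemmas \ref{comp} and \ref{loc} it is $O(\ep)$ in $H^\kappa(\R^{1+n})$. So it meets finitely many cells, and $\|\Theta\|_{\mu\nu}\lesssim\ep$.

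Given $T\ge4$, let $\zeta_0$ be smooth, one on $(-\infty,1]$ and zero on $[2,\infty)$. Put $w^0=0$, and let $w^{l+1}$ be the forward solution of
\[
\square w^{l+1}=\zeta_0(t/T)F(w^l)+\Theta.
\]
The cells which meet $t\le2T$, and their neighbors, have $\mu+\nu\le L_0:=\lceil\ln 2T\rceil+4$. Let $L=L_0+C_0+1$.

\Part2{Estimate of the iterates}
We show by induction that, for a small constant $\eta\in(0,1)$,
\begin{equation}\label{ind}
e^{\beta_j\mu+\alpha_j\nu}[w_j^l]_{\mu\nu}\le\eta\,e^{\gamma(\mu+\nu-L)}W_j(\mu,\nu),\qquad\mu+\nu\le L_0.
\end{equation}
Apply Lemma \ref{lin} to $w_i^{l+1}$ and multiply by $e^{\beta_i\mu+\alpha_i\nu}$. The term $\Theta$ contributes at most
\[
C\ep e^{-E_i\mu-H_i\nu}\le C\ep e^{\gamma L}\vartheta^{-1}\,e^{\gamma(\mu+\nu-L)}W_i.
\]
Now consider an arrow $\tau:j\to i$. Replacing $\mu$ by $\mu+C_0$ only changes constants, so we may assume $\mu'\le\mu$ and $\mu'+\nu'\le\mu+\nu<L$. Then we can write
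\[
\mu'=\mu_1,\quad\nu'=\mu_2+\nu_1,\quad\mu=\mu_1+\mu_2+\mu_3,\quad\nu=\nu_1+\nu_2,\quad\mu_3\nu_1=0,
\]
with nonnegative integers, and $\max(\mu,\mu'+\nu')=\mu+\nu_1$. Since $n=2h+1$,
\begin{multline}\label{expo}
\beta_i\mu+\alpha_i\nu-h(\mu+\nu)+\mu'+n(\mu'+\nu')-h(\mu+\nu_1)-p(\beta_j+k)\mu'-p\alpha_j\nu'\\
=-B\mu_1-S\mu_2-E_i\mu_3-A\nu_1-H_i\nu_2.
\end{multline}
Moreover $p\gamma(\mu'+\nu'-L)\le\gamma(\mu+\nu-L)-p\gamma(\mu_3+\nu_2)$. By \eqref{nl} and \eqref{ind}, the arrow therefore contributes at most $C\eta^pe^{\gamma(\mu+\nu-L)}\mathcal K_\tau(W_j^p)$.

In view of \eqref{W}, the induction closes if $C(\eta^{p_*}+\ep e^{\gamma L}\vartheta^{-1})\le\eta$. Once $\eta$ is fixed, this holds whenever
\begin{equation}\label{small}
\ep e^{\gamma L}\le c\,\vartheta.
\end{equation}

\Part3{Conclusion}
Under \eqref{small}, the functions $(w^l,\pa w^l)$ are uniformly bounded on $t\le T$. By the energy inequality they converge there to a bounded $(w,\pa w)$ with $\square w=F(w)+\Theta$. By uniqueness $w=\zeta u$ for $t<\min(T,T_\ep)$, so $T_\ep>T$ by Lemma \ref{loc}. As $L=\ln T+O(1)$, the condition \eqref{small} gives the three cases of the theorem.\qed

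\subsection{Proof of Lemma \ref{comp}}
By homogeneity we assume $|w|\le1$. The squared $H^\kappa(\R^d)$ norm is equivalent to the sum of the squared norms in $L^2(\R^{d-1};H^\kappa(\R))$ over the coordinate directions. So it suffices to show $\||w|^p\|_{\dot H^\kappa}\lesssim\|w\|_{H^\kappa}$ for $d=1$. Then $w'$ is continuous and vanishes at infinity.

\Part1{A weighted inequality}
We claim that for $0<\theta<1$,
\begin{equation}\label{LV}
\int_{w'\ne0}|w'|^{2\kappa}|w|^{-\theta}dx\lesssim\|w\|_{H^\kappa}^2.
\end{equation}
If $b=|w'(x_0)|>0$, let $I$ be the largest open interval centered at $x_0$ on which $|w'-w'(x_0)|\le b/2$, and let $\ell$ be its length. The component of $w$ in the direction $w'(x_0)$ has derivative at least $b/2$ on $I$. Hence $b\ell\le4$ and $\int_I|w|^{-\theta}\lesssim b^{-\theta}\ell^{1-\theta}$. With $q=4\kappa/3>2$ we get
\[
\int_I|w'|^{2\kappa}|w|^{-\theta}\lesssim b^q\ell^{1-q/2}(b\ell)^{q/2-\theta}\lesssim b^q\ell^{1-q/2}
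\lesssim\int_I\int_I\frac{|w'(x)-w'(y)|^q}{|x-y|^{1+q/2}}dx\,dy.
\]
The last step is Morrey's inequality for $W^{1/2,q}(I)$, since $w'$ oscillates by at least $b/2$ on $I$.

A compact subset of $\{w'\ne0\}$ has a finite cover by such intervals with overlap at most two. So, in terms of the Littlewood--Paley pieces $w_l$ of $w$, the left side of \eqref{LV} is at most
\[
C\|w'\|_{W^{1/2,q}}^q\lesssim\sum_{l\ge0}2^{3lq/2}\|w_l\|_{L^q}^q\lesssim\sum_{l\ge0}2^{2\kappa l}\|w_l\|_{L^2}^2,
\]
where we used $\|w_l\|_{L^\infty}\lesssim1$. This proves \eqref{LV}.

\Part2{Taylor expansion}
Let $k\in\{1,2\}$ be the integer part of $\kappa$, and $d\pi=|y|^{-1-2\kappa}dy$. Let $R(x,y)$ be $w(x+y)$ minus its Taylor polynomial of degree $k$ at $x$. By Plancherel's theorem, $\iint|R|^2d\pi\,dx\approx\|w\|_{\dot H^\kappa}^2$. Expressing the norm by third differences, we also have for $\Phi\in L^2$
\[
\|\Phi\|_{\dot H^\kappa}^2\lesssim\iint|\Phi(x+y)-Q_x(y)|^2d\pi\,dx,
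\]
for any polynomials $Q_x$ of degree at most two with $Q_x(0)=\Phi(x)$.

Choose $p_0\le p$ with $\kappa-1/2<p_0<\min(\kappa,2)$. Let $G$ be $|\cdot|^p$ times a cutoff equal to one on the unit ball. Then $|G^{(l)}(w)|\lesssim|w|^{p_0-l}$ for $l\le3$, and $G'$ is bounded and H\"older continuous of order $p_0-1$. Below, $w,w',w''$ are evaluated at $x$. Let $Q_x$ be the Taylor polynomial of degree $k$ of $y\mapsto G(w+yw')$, plus $G'(w)w''y^2/2$ if $k=2$. It is defined for a.e.\ $x$, because $w'=0$ a.e.\ on $\{w=0\}$.

The difference $G(w(x+y))-Q_x(y)$ consists of three errors. The first comes from replacing $w(x+y)$ by its Taylor polynomial, and is $O(|R|)$. The second is the Taylor remainder of $G(w+yw')$, which is
\[
O\big(|w|^{p_0}\min(z^{k+1},z^{\max(k,p_0)})\big),\qquad z=|yw'|/|w|.
\]
As $\max(k,p_0)<\kappa<k+1$, its squared $L^2(d\pi)$ norm is $O(|w'|^{2\kappa}|w|^{-2(\kappa-p_0)})$, and \eqref{LV} applies. The third occurs only if $k=2$, and is
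\begin{multline*}
G(w+yw'+y^2w''/2)-G(w+yw')-G'(w)w''y^2/2\\
=O\big(y^2|w''|\min(1,|yw'|+y^2|w''|)^{p_0-1}\big).
\end{multline*}
As $0<\kappa-2<p_0-1$, its squared $L^2(d\pi)$ norm is at most
\[
C|w''|^2\big(|w'|^{2\kappa-4}+|w''|^{\kappa-2}\big)\lesssim|w'|^{2\kappa}+|w''|^\kappa.
\]
We conclude by \eqref{LV} and the Gagliardo--Nirenberg inequality $\|w''\|_{L^\kappa}^\kappa\lesssim\|w\|_{L^\infty}^{\kappa-2}\|w\|_{H^\kappa}^2$.\qed

\subsection{Proof of Lemma \ref{lin}}\

\Part1{Reduction}
Put $v=t^hu$ and $G=t^{h+1}\sigma F$. From $\square=e^{-2s}(\pa_s^2+2h\pa_s-\Delta_{\mathbb H^n})$ we find
\begin{equation}\label{hyp}
v_{ss}+(\mathcal P+\Delta_\omega)v=G,\qquad\mathcal P=-\Delta_\M+h(h+1)\cosh^{-2}\varrho.
\end{equation}
Also $dt\,dx=t^{2h+1}\sigma\,ds\,d\M$. The vector fields $Y=\sigma\pa$ are
\[
\sigma\pa_t=\pa_s-\tanh\varrho\,\pa_\varrho,\qquad
\sigma\nabla_x=\omega(\pa_\varrho-\tanh\varrho\,\pa_s)+\frac{\nabla_\omega}{\sinh\varrho\cosh\varrho}.
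\]
They are smooth on $\R\times\M$, and bounded with all their derivatives.

Since $t$ and $t-r$ do not decrease along future causal curves, only the cells in the stated sum influence the cell $(\mu,\nu)$. For an arbitrary fixed $R$, let
\[
Q_{\mu\nu}=\{|s-\mu-\nu/2|<R,\ |\varrho-\nu/2|<R\}.
\]
It suffices to prove, for $G\in C_0^\infty(Q_{\mu'\nu'})$ and $b=0,4$, that
\begin{equation}\label{cell}
\|(v,v_s,Yv)\|_{L^\infty_sH^b(Q_{\mu\nu})}\lesssim e^{-h(\mu-\mu'-\nu')_+}\|G\|_{L^2_sH^b}.
\end{equation}
Indeed, after inserting cutoffs we can interpolate to $b=\kappa$. Returning to $u$ and $F$ and summing over the cells then gives the lemma.

\Part2{The case $b=0$}
Let $\|G\|_{L^2}=1$ and $T'=e^{\mu'+\nu'}$. Denote by $\bar F$ the root mean square of $F$ over the spheres $r=\mathrm{const}$, and similarly for other functions. Then
\begin{equation}\label{L1}
\|F\|_{L^1(dt\,dx)}\le\|\bar F\|_{L^1(dt\,dx)}\lesssim T'^h.
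\end{equation}

First let $\mu\ge\mu'+\nu'+C$ with $C$ large. For $(t,x)\in Q_{\mu\nu}$ and $(t',x')\in Q_{\mu'\nu'}$, the quantity $q=(t-t')^2-|x-x'|^2$ satisfies $q\approx t\sigma$ and $|\pa_sq|+|Yq|\lesssim t\sigma$. The fundamental solution is there a constant multiple of $q^{-h}$ (zero if $n=3$). By \eqref{L1}, $|v|+|v_s|+|Yv|\lesssim(T'/\sigma)^h$, which gives \eqref{cell}.

For the other cells we need a uniform bound. The energy inequality for \eqref{hyp} gives
\begin{equation}\label{en}
\sup_s\int_\M\big(v_s^2+v_\varrho^2+\sinh^{-2}\varrho\,|\nabla_\omega v|^2\big)d\M\lesssim1.
\end{equation}
This controls $v_s$ and $Yv$, and it remains to estimate $v$.

Let $n\le3$, and let $U$ be the forward solution of $\square U=\bar F$. The fundamental solution is positive, so Minkowski's inequality over the rotation group gives $\bar u\le U$. Apply \eqref{1d} to $U$. Here $K(t,\rho)$ is nonincreasing in $\rho$ and vanishes for $\rho\ge t$. Thus d'Alembert's formula, \eqref{cap} and \eqref{L1} give, for $0<\xi\le2t$,
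\[
(\xi/t)^h\int_{t-r\le\xi/2}U\,dx\lesssim J(t,t-\xi)\le\xi\int K(t',t'-\xi)\,dt'\lesssim\xi^{1+h}.
\]
Take $\xi=\min(Ce^\mu,2t)$ and integrate over $t\approx e^{\mu+\nu}$. We obtain
\[
\int_{Q_{\mu\nu}}\bar v\,ds\,d\M=\int_{Q_{\mu\nu}}\frac{\bar u\,dt\,dx}{t^{h+1}\sigma}\lesssim1.
\]
The function $\bar v$ depends only on $(s,\varrho)$, so \eqref{en} bounds its whole gradient in $L^2(Q_{\mu\nu})$. Poincar\'e's inequality bounds $\bar v$, hence $v$, in $L^2(Q_{\mu\nu})$. The bound on $v_s$ upgrades this to $L^\infty_sL^2$.

Let $n=4$. The coefficient $\psi$ of a spherical harmonic of degree $\ell$ in $r^hu$ solves
\[
\psi_{tt}-\psi_{rr}+(\ell+h)(\ell+h-1)r^{-2}\psi=\Psi,
\]
where $\Psi$ is the corresponding coefficient of $r^hF$. Both are $r^{\ell+h}$ times a smooth function of $(t,r^2)$. They contribute $\int\psi^2d\varrho$ and $\int e^{4s}\Psi^2d\varrho$ to $\int v^2d\M$ and $\int G^2d\M$. All of this depends only on $\ell+h$. So the bound for $v$ follows, mode by mode, from the case $n=2$ with degree $\ell+1$.

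\Part3{The case $b=4$}
The operator $\mathcal P$ commutes with $\pa_s$ and $\Delta_\omega$. Hence Part 2, with a larger $R$, applies to $\mathcal P^2v$ with source $\mathcal P^2G$. Interior elliptic estimates on $\M$, which are uniform in $\nu$, bound $v$ and $v_s$ in $H^4$. Finally
\[
\mathcal P^2Yv=Y\mathcal P^2v+[\mathcal P^2,Y]v,
\]
and the commutator contains at most four derivatives on $\M$ of $v$ and $v_s$, with bounded coefficients. One more elliptic estimate bounds $Yv$ in $H^4$.\qed

\subsection{Proof of Lemma \ref{wt}}
By \eqref{ab} we have $E_i+p\gamma>0$. Also $H_i+p\gamma\ge0$, with equality exactly when $\bc_i=1$. Fix $\delta>0$ smaller than every positive number among the rates in the operators $\mathcal K_\tau$ and the numbers $E_i+\gamma$, $H_i+\gamma$. With $X=1+\mu$ and $Z=1+\nu$, we look for
\[
W_j=\vartheta e^{-\delta(\mu+\nu)}+\sN_j(Z)e^{-\delta\mu}+\sI_j(X)e^{-\delta\nu}+\sC_j(X,Z).
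\]
Call a nonnegative function of variables in $[1,L]$ \emph{moderate} if it is nondecreasing, and multiplying one variable by $y\ge1$ increases it by at most a factor $y^C$, with $C$ independent of $L$. We require $\sN_j,\sI_j,\sC_j$ to be moderate, and
\begin{equation}\label{compat}
\sN_j(1),\,\sI_j(1)\le\vartheta,\qquad\sC_j(1,Z)\le\sN_j(Z),\qquad\sC_j(X,1)\le\sI_j(X).
\end{equation}
Let $\ba,\bb,\bs\in\{0,1\}$ be the indicators of $A=0$, $B=0$, $S=0$, and write $X\vee Z=\max(X,Z)$. For all $i$ and all $\tau:j\to i$ we also require
\begin{equation}\label{rec}
\begin{aligned}
\sN_i(Z)&\ge\bc_i\vartheta,\qquad\sC_i(X,Z)\ge\bc_i\sI_i(X),\\
\sN_i(Z)&\ge\ba Z^{\bc_i}\sN_j(Z)^p,\\
\sI_i(X)&\ge\max\big\{\bs\sN_j(X)^p,\ \bb\sI_j(X)^p,\ \bb\bs X\sC_j(X,X)^p\big\},\\
\sC_i(X,Z)&\ge\ba Z^{\bc_i}\max\big\{\bs\sN_j(X\vee Z)^p,\ \bb\sC_j(X,Z)^p,\ \bb\bs X\sC_j(X,X\vee Z)^p\big\}.
\end{aligned}
\end{equation}

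\Part1{These conditions give $\mathcal K_\tau(W_j^p)\lesssim W_i$}
Neighboring values of $W_j$ are comparable by moderation. Since $W_i(\mu-\mu_3,\nu)\le e^{\delta\mu_3}W_i(\mu,\nu)$, it suffices to treat the terms with $\mu_3=0$. If $\Phi(l_1,l_2)$ is moderate in $(1+l_1,1+l_2)$ and $b_1,b_2\in\{0\}\cup(\delta,\infty)$, then
\[
\sum_{l_1+l_2=l}e^{-b_1l_1-b_2l_2}\Phi(l_1,l_2)\lesssim
\begin{cases}
e^{-\delta l}\Phi(0,0)&b_1,b_2>0,\\
\Phi(l,0)&b_1=0<b_2,\\
\Phi(0,l)&b_2=0<b_1,\\
(1+l)\Phi(l,l)&b_1=b_2=0.
\end{cases}
\]
Apply this first in $(\mu_1,\mu_2)$ and then in $(\nu_1,\nu_2)$ to the $p$-th power of each term of $W_j$, and use \eqref{compat}. Write $\Omega=e^{-\delta\nu}+\bc_i$. Up to constants, the first and third terms contribute
\[
\vartheta e^{-\delta\mu}\Omega+\bb\sI_j(X)^p\Omega.
\]
The second term, and the fourth term if $B>0$, contribute
\[
\vartheta e^{-\delta\mu}\Omega+\ba Z^{\bc_i}\sN_j(Z)^pe^{-\delta\mu}+\bs\sN_j(X)^p\Omega+\ba\bs Z^{\bc_i}\sN_j(X\vee Z)^p.
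\]
If $B=0$, the fourth term contributes
\[
\sI_j(X)^p\Omega+\ba Z^{\bc_i}\sC_j(X,Z)^p+\bs X\sC_j(X,X)^p\Omega+\ba\bs XZ^{\bc_i}\sC_j(X,X\vee Z)^p.
\]
The first line of \eqref{rec} gives $\vartheta e^{-\delta\mu}\Omega\le W_i$ and $\sI_i(X)\Omega\le W_i$. By the other lines, every term above is then at most $W_i$.

\Part2{The case $\alpha\ne h$}
Here all $\bc_i=0$. Let $d_j=\alpha_j-\beta_j$. Take $\sN_j=\sI_j=1$. Take $\sC_j=1$ if $d_j=0$ or $d_j\ge1$, and $\sC_j=0$ otherwise. By \eqref{ABS},
\[
S-A=d_i,\qquad S-B=1+p(d_j-k).
\]
If $A=S=0$, then $d_i=0$ and $\sC_i=1$. Suppose $\sC_j=1$ and $B=0$. Then $S\ge0$ excludes $(d_j,k)=(0,1)$, so $d_j\ge k$ and $S\ge1$. Thus $\bs=0$, and if $A=0$ then $d_i\ge1$ and $\sC_i=1$. This proves \eqref{rec}, and \eqref{compat} is clear.

The numbers $E_i+\gamma$ and $H_i+\gamma$ are nonnegative. They can both vanish only if $\beta=\alpha+h$, which is excluded by \eqref{ab} for $n\ge3$ and by assumption for $n=2$. So the first inequality in \eqref{W} holds as well.

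\Part3{The case $\alpha=h$}
Now $E_i>0$, so the first inequality in \eqref{W} follows from $\sN_i\ge\bc_i\vartheta$. We first solve \eqref{rec} for $X,Z\in\{1,L\}$. Start from zero, and repeatedly replace each function by the maximum of its lower bounds in \eqref{rec}, using the new $\sI_i$ in the bound $\bc_i\sI_i$. This gives an increasing sequence. Each step preserves monotonicity in $X$ and $Z$. It also preserves \eqref{compat}, as one sees by setting $X=1$ or $Z=1$ in \eqref{rec} and using $\vartheta\le1$.

At $X=Z=L$ the recursion is exactly the table \eqref{moves}. So the limit value of a function there is the supremum of
\begin{equation}\label{val}
\big(\vartheta L^{r_1/P_1+\dots+r_l/P_l}\big)^{P_l},\qquad P_l=p_1\cdots p_l,
\end{equation}
over the finite chains ending in the corresponding state and index. If the chain extends to an infinite one, \eqref{val} is at most $1$ by \eqref{lambda}. Any $3m$ consecutive moves contain a cycle, so every chain is an extendable one followed by at most $3m$ moves. Hence all limit values are at most $L^C$. If no chain reaches a given state and index, the function vanishes identically. Otherwise a chain of length at most $3m$ reaches it, and all its values are at least $\vartheta^C\ge L^{-C'}$.

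Extend each $\sN_j$ and $\sI_j$ to $[1,L]$ as a monomial. Extend $\sC_j$ as a monomial $cX^{b_1}Z^{b_2}$ on each of the sets $X\le Z$ and $X\ge Z$, which are triangles in logarithmic coordinates. By the bounds just obtained, the exponents are nonnegative and bounded independently of $L$, so the functions are moderate. On each triangle, \eqref{compat} and \eqref{rec} are inequalities between monomials. They hold at the vertices, and therefore everywhere.\qed

\section{Proof of Theorem \ref{t2}}\label{s4}

For $6\le\xi\le t$ we introduce
\[
z_i(t,\xi)=(t\xi)^{-h}\Big(\ep+\int_{\xi/2}^{t-\xi/2}(\xi/t')^h\int_{t'-|x|\le\xi/4}F_i\,dx\,dt'\Big).
\]
This is a lower bound for the average size of $u_i$ within distance $\xi$ of the cone. We use two lemmas, which are proved afterwards.

\begin{lmm}\label{low}
For every $\tau:j\to i$ and $24\le\xi\le t$,
\[
z_i(t,\xi)\gtrsim\int_{\xi/2}^{t-\xi/2}\int_6^{\xi/4}(t'/t)^h\big(\xi'^{-k}z_j(t',\xi')\big)^pd\xi'\,dt'.
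\]
\end{lmm}

\begin{lmm}\label{apr}
If $t$ is large and the solution exists on $[2,2t]$, then $z_j(t,\xi)\lesssim(t/\xi)^ht^{-\beta_j}$.
\end{lmm}

We also use the following fact. Let $p_1,p_2,\dots$ be powers of the system and $P_l=p_1\cdots p_l$. Since $\sum l/P_l$ is uniformly bounded,
\begin{equation}\label{iter}
X_l\ge C^{-l}L^{r_l}X_{l-1}^{p_l}\ \ (1\le l\le l_0)\quad\Longrightarrow\quad
X_0\,L^{\sum_{l\le l_0}r_l/P_l}\lesssim X_{l_0}^{1/P_{l_0}}.
\end{equation}

\Part1{The case $\alpha>h$}
Suppose that the solution exists on $[2,6T]$ with $T$ large. Lemma \ref{apr} and $z_j\ge\ep(t\xi)^{-h}$ give $\ep T^{\beta-2h}\lesssim1$. It remains to show $\ep T^{\alpha-h}\lesssim1$.

Start at $j_0$ with $\alpha_{j_0}=\alpha$, and follow arrows $j_0\to j_1\to\cdots$ with $A=0$. Stop at the first $l_0$ such that $P_{l_0}\ge\ln T$ or an arrow with $S=0$ leaves $j_{l_0}$. This is possible by \eqref{tight}, and $l_0\lesssim\ln\ln T$. Let $T_l=(2-2^{-l})T$ and $\xi_l=6\cdot8^l$, so that $\xi_{l+1}\le2^{-l-2}T$ for $l\le l_0$. Put
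\[
X_l=T^{\alpha_{j_l}}\inf\{z_{j_l}(t,\xi):T_l\le t\le2T,\ \xi_l\le\xi\le2\xi_l\}.
\]
Then $X_0\gtrsim\ep T^{\alpha-h}$. In Lemma \ref{low}, restrict the integral to
\[
T_l\le t'\le T_l+2^{-l-2}T,\qquad\xi_l\le\xi'\le2\xi_l.
\]
Since $A=0$, this gives $X_{l+1}\ge C^{-l-1}X_l^{p_{l+1}}$ for $l<l_0$.

If $P_{l_0}\ge\ln T$, we use the bound $X_{l_0}\le T^C$ from Lemma \ref{apr}. Otherwise there is an arrow $j_{l_0}\to i$ with $S=0$. The same restriction then gives
\[
C^{-l_0-1}X_{l_0}^p\le T^{\beta_i}z_i(3T,T)\lesssim1.
\]
In both cases $X_{l_0}^{1/P_{l_0}}\lesssim1$, and \eqref{iter} with all $r_l=0$ yields $X_0\lesssim1$.

\Part2{The case $\alpha=h$}
Suppose that the solution exists on $[2,2e^L]$ with $L$ large. For real $\mu\ge2$, $\nu\ge0$ with $\mu+\nu\le L$, let
\[
\Lambda_j(\mu,\nu)=e^{\beta_j\mu+\alpha_j\nu}z_j(e^{\mu+\nu},e^\mu)\ge\ep e^{-E_j\mu-H_j\nu}.
\]
Substitute $\xi'=e^{\mu_1}$ and $t'=e^{\mu+\nu_1}$ in Lemma \ref{low}. With $\mu_2=\mu-\mu_1$ and $\nu_2=\nu-\nu_1$, we find the kernel of \eqref{expo} again: for $\mu\ge4$ and $\nu\ge1$,
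\begin{equation}\label{logk}
\Lambda_i(\mu,\nu)\gtrsim\int_2^{\mu-2}\int_0^{\nu-1}e^{-B\mu_1-S\mu_2-A\nu_1-H_i\nu_2}\Lambda_j(\mu_1,\mu_2+\nu_1)^pd\nu_1\,d\mu_1.
\end{equation}

Fix an infinite chain, with indices $j_0,j_1,\dots$. Let $l_0$ be the first index with $P_{l_0}\ge L$, so $l_0\lesssim\ln L$. To the state reached after $l$ moves we attach a pair $(\bar\mu,\bar\nu)$, and the following region within $\mu+\nu\le L$:
\[
\sN:\ \bar\mu\le\mu\le\bar\mu+1,\ \nu\ge\bar\nu;\qquad
\sI:\ \mu\ge\bar\mu,\ 2\le\nu\le4;\qquad
\sC:\ \mu\ge\bar\mu,\ \nu\ge\bar\nu.
\]
Let $X_l$ be the infimum of $\Lambda_{j_l}$ over this region. The first pair is $(2,2)$, and $X_0\gtrsim\ep$ because $H_{j_0}=0$.

For the $l$-th move, $l\le l_0$, put $\Delta=L/(20l^2)\ge3$. We define the new pair, and restrict the integral in \eqref{logk}, as follows:
\[
\begin{array}{c|c|c}
\text{move}&\text{new pair}&\text{range of integration}\\ \hline
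\sN\to\sN,\ \sN\to\sC&(\bar\mu+3,\bar\nu+\Delta)&\mu_1\in[\bar\mu,\bar\mu+1],\ \nu_2\in[1,\Delta]\\
\sC\to\sC&(\bar\mu+\Delta,\bar\nu+\Delta)&\mu_2\in[2,\Delta],\ \nu_2\in[1,\Delta]\\ \hline
\sN\to\sI&(\bar\mu+\bar\nu+1,2)&\mu_1\in[\bar\mu,\bar\mu+1],\ \nu_1\in[0,1]\\
\sI\to\sI&(\bar\mu+3,2)&\mu_2\in[2,3],\ \nu_1\in[0,1]\\
\sC\to\sI&(\bar\mu+\bar\nu+\Delta,2)&\mu_1\in[\bar\mu,\bar\mu+\Delta],\ \nu_1\in[0,1]
\end{array}
\]
For $(\mu,\nu)$ in the new region, the range lies in the domain of \eqref{logk}, and $(\mu_1,\mu_2+\nu_1)$ lies in the old region. A chain never returns to $\sN$ after leaving it, so $\bar\mu\le3l$ when the $l$-th move starts from $\sN$. Using the conditions in \eqref{moves}, we see that the integral of the kernel over the range is at least $C^{-l}\Delta^{r_l}$. In the last three rows the bound $\nu\le4$ is needed only if $H_i>0$, so these rows also cover the moves which end in $\sC$ when $\bc_i=1$. Thus, with a larger $C$,
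\[
X_l\ge C^{-l}L^{r_l}X_{l-1}^{p_l}.
\]

Each move increases $\bar\mu+\bar\nu$ by at most $2\Delta$, so this sum stays below $L/2$. The last region therefore contains a point with $\mu+\nu=L$, and Lemma \ref{apr} gives $X_{l_0}\le e^{CL}$. Since $P_{l_0}\ge L$ and $\sum_{l>l_0}r_l/P_l\lesssim1/L$, we obtain from \eqref{iter}
\[
\ep L^{\sum_{l\ge1}r_l/P_l}\lesssim1,
\]
uniformly in the chain. Hence $\ep L^\lambda\lesssim1$, which proves the theorem.\qed

\subsection{Proof of Lemma \ref{low}}
Apply \eqref{1d} to $u_j$, with $K=0$ for $t<2$. Let $3\le\xi\le t$. Integrating along the two characteristics through $(t,t-\xi)$, we find at that point
\[
J_t-J_\rho=\ep\int g_j\,dx+\int_0^tK(t',t'-\xi)\,dt',\qquad
J_t+J_\rho=\int_0^tK(t',2t-\xi-t')\,dt'.
\]
The function $K$ is nonnegative, nonincreasing in $\rho$, and zero for $\rho\ge t'$. So the last integrand vanishes for $t'\le t-\xi/2$, and is at most $K(t',t'-\xi)$. It follows that
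\[
\min(J_t,-J_\rho)\ge\frac\ep2\int g_j\,dx+\frac12\int_0^{t-\xi/2}K(t',t'-\xi)\,dt'.
\]
Now let $6\le\xi\le t$. Use this with $\xi$ replaced by any number in $[\xi/2,\xi]$. By \eqref{cap},
\[
\min(J_t,-J_\rho)(t,\rho)\gtrsim(t\xi)^hz_j(t,\xi)\qquad\text{for }t-\xi\le\rho\le t-\xi/2.
\]
The integral $\int|Du_j|\phi_{t-\xi}\,dx$ dominates $J_t(t,t-\xi)$ if $D=\pa_t$. It dominates $-J_\rho(t,t-\xi)$ if $D=\nabla_x$, because $J_\rho$ is the average over $\theta$ of $\int_{x\cdot\theta>\rho}\theta\cdot\nabla u_j\,dx$. It dominates $J(t,t-\xi)-J(t,t-\xi/2)$ if $D=1$. Using \eqref{cap} again, in all cases
\begin{equation}\label{avg}
\frac1{\xi t^{2h}}\int_{t-|x|\le\xi}|Du_j|\,dx\gtrsim\xi^{-k}z_j(t,\xi).
\end{equation}

Let $w(y)=t^{-2h}\int_{|x|=t-y}|Du_j|\,dS$. By H\"older's inequality on spheres, Hardy's inequality and \eqref{avg},
\begin{align*}
t^{-2h}\int_{t-|x|\le\xi}F_i\,dx&\gtrsim\int_0^\xi w^p\,dy\gtrsim\int_0^\xi\Big(\frac1{\xi'}\int_0^{\xi'}w\,dy\Big)^pd\xi'\\
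&\gtrsim\int_6^\xi\big(\xi'^{-k}z_j(t,\xi')\big)^pd\xi'.
\end{align*}
Inserting this, with $(t',\xi/4)$ in place of $(t,\xi)$, in the definition of $z_i$ gives the lemma.\qed

\subsection{Proof of Lemma \ref{apr}}
As in \cite{Sid}, we use spatial integrals. The function
\[
V_j(t)=\frac d{dt}\int u_j\,dx=\ep\int g_j\,dx+\int_2^t\int F_j\,dx\,dt'
\]
is positive and nondecreasing, and $z_j(t,\xi)\lesssim(t\xi)^{-h}V_j(t)$. So we need to show $V_j(T)\lesssim T^{2h-\beta_j}$ when the solution exists on $[2,2T]$.

There is $t_1$, independent of $\ep$, such that $\int u_j\,dx\ge0$ for $t\ge t_1$. Hence $\int u_j(t)\,dx\ge(t-t')V_j(t')$ for $t_1\le t'\le t$. We also have $\int|\pa_tu_j|\ge V_j$, and $n\int u_j=-\int x\cdot\nabla u_j$ when $D=\nabla_x$. Thus, for each choice of $D$,
\[
\int|Du_j(t)|\,dx\gtrsim t^{-k}(t-t')V_j(t').
\]
Let $T\ge t_1$ and $T_l=(2-2^{-l})T$. Apply H\"older's inequality on $|x|\le t$ and integrate over $[T_l,T_{l+1}]$. For $\tau:j\to i$ this gives
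\[
V_i(T_{l+1})\ge C^{-l-1}T^{1-n(p-1)+p(1-k)}V_j(T_l)^p.
\]
By \eqref{tight} we can follow arrows $j=j_0\to j_1\to\cdots$ with $B=0$. For $X_l=T^{\beta_{j_l}-2h}V_{j_l}(T_l)$, the last inequality reads $X_{l+1}\ge C^{-l-1}X_l^{p_{l+1}}$. The sequence $X_l$ is bounded, because all $V_i(2T)$ are finite. Letting $l_0\to\infty$ in \eqref{iter} gives $X_0\lesssim1$.\qed

\section{Proof of Corollary \ref{cor}}\label{s5}

(i) The solution of \eqref{bell} is $\beta=2/(q-1)$ and $\alpha=(\beta+1)/q=h<\beta$. Both arrows have $A>0$. The arrow $|\pa_tu|^p$ has $B>0$, and the arrow $|u|^q$ has $B=S=0$. So the first move of a chain gains nothing, and each later move gains at most one. All these gains are achieved by using only $|u|^q$, which has the smaller power, and always ending in $\sC$. Hence $\lambda=\sum_{l\ge2}q^{-l}=1/(q(q-1))$.

(ii) One checks that \eqref{bell} is solved by the stated $\alpha_u,\alpha_v$ together with
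\[
\beta_u=\alpha_u-1+\frac1p,\qquad\beta_v=\alpha_v+\frac1{pq}.
\]
The arrow $v\to u$ has $A=B=0<S$, and the arrow $u\to v$ has $B=S=0<A$. On the critical curve, the best chains and their gains are as follows:
\[
\begin{array}{c|l|l|c}
&\text{states}&\text{gains}&\lambda\\ \hline
\alpha_u=h>\alpha_v&\sN_u,\sI_v,\sC_u,\sI_v,\sC_u,\dots&0,0,1,0,1,0,\dots&\frac1{p(pq-1)}\\[2pt]
\alpha_v=h>\alpha_u&\sN_v,\sN_u,\sC_v,\sC_u,\sC_v,\dots&0,0,0,1,0,1,\dots&\frac1{pq(pq-1)}\\[2pt]
\alpha_u=\alpha_v=h&\sN_v,\sN_u,\sC_v,\sC_u,\sC_v,\dots&1,0,1,1,1,1,\dots&\frac{p+1/(pq)}{pq-1}
\end{array}
\]
In the last case $p+1/(pq)=q+1/p$, and chains starting at $u$ give at most the smaller value $(1+1/p)/(pq-1)$. Thus $\lambda>0$ on the whole critical curve, and the corollary follows from Theorems \ref{t1} and \ref{t2}.\qed

\begin{thebibliography}{99}

\bibitem{AKT} R. Agemi, Y. Kurokawa and H. Takamura, Critical curve for $p$-$q$ systems of nonlinear wave equations in three space dimensions, \emph{J. Differential Equations} 167 (2000), 87--133.

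\bibitem{BS} G. Bourdaud and W. Sickel, Composition operators on function spaces with fractional order of smoothness, \emph{RIMS K\^oky\^uroku Bessatsu} B26 (2011), 93--132.

\bibitem{DFW} W. Dai, D. Fang and C. Wang, Global existence and lifespan for semilinear wave equations with mixed nonlinear terms, arXiv:1810.10232.

\bibitem{DLW2} W. Dai, M. Liu and C. Wang, Critical curve for three-dimensional radial wave systems with distinct speeds, arXiv:2611.07710.

\bibitem{DLW} W. Dai, M. Liu and C. Wang, Long-time existence for wave systems with derivative nonlinearities, arXiv:2611.27078.

\bibitem{DGM} D. Del Santo, V. Georgiev and E. Mitidieri, Global existence of the solutions and formation of singularities for a class of hyperbolic systems, in \emph{Geometrical Optics and Related Topics}, Birkh\"auser, 1997, 117--140.

\bibitem{Deng} K. Deng, Blow-up of solutions of some nonlinear hyperbolic systems, \emph{Rocky Mountain J. Math.} 29 (1999), 807--820.

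\bibitem{GLS} V. Georgiev, H. Lindblad and C. D. Sogge, Weighted Strichartz estimates and global existence for semilinear wave equations, \emph{Amer. J. Math.} 119 (1997), 1291--1319.

\bibitem{HZ} W. Han and Y. Zhou, Blow up for some semilinear wave equations in multi-space dimensions, \emph{Comm. Partial Differential Equations} 39 (2014), 651--665.

\bibitem{HWY12} K. Hidano, C. Wang and K. Yokoyama, The Glassey conjecture with radially symmetric data, \emph{J. Math. Pures Appl.} 98 (2012), 518--541.

\bibitem{HWY16} K. Hidano, C. Wang and K. Yokoyama, Combined effects of two nonlinearities in lifespan of small solutions to semi-linear wave equations, \emph{Math. Ann.} 366 (2016), 667--694.

\bibitem{HY} K. Hidano and K. Yokoyama, Life span of small solutions to a system of wave equations, \emph{Nonlinear Anal.} 139 (2016), 106--130.

\bibitem{ISW} M. Ikeda, M. Sobajima and K. Wakasa, Test function method for blow-up phenomena of semilinear wave equations and their weakly coupled systems, arXiv:1807.03937.

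\bibitem{John} F. John, Blow-up of solutions of nonlinear wave equations in three space dimensions, \emph{Manuscripta Math.} 28 (1979), 235--268.

\bibitem{Kadar} I. Kadar, Small data nonlinear wave equation numerology: the role of asymptotics, arXiv:2302.07312.

\bibitem{KKS} H. Kubo, K. Kubota and H. Sunagawa, Large time behavior of solutions to semilinear systems of wave equations, \emph{Math. Ann.} 335 (2006), 435--478.

\bibitem{Lin} H. Lindblad, Blow-up for solutions of $\square u=|u|^p$ with small initial data, \emph{Comm. Partial Differential Equations} 15 (1990), 757--821.

\bibitem{Sid} T. C. Sideris, Nonexistence of global solutions to semilinear wave equations in high dimensions, \emph{J. Differential Equations} 52 (1984), 378--406.

\bibitem{Tat} D. Tataru, Strichartz estimates in the hyperbolic space and global existence for the semilinear wave equation, \emph{Trans. Amer. Math. Soc.} 353 (2001), 795--807.

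\bibitem{YZ} B. T. Yordanov and Q. S. Zhang, Finite time blow up for critical wave equations in high dimensions, \emph{J. Funct. Anal.} 231 (2006), 361--374.

\end{thebibliography}

\end{document}
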